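\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Lie}{\mathfrak L}
\newcommand{\ba}[1]{\overline{#1}}
\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\vst}[2]{G_{#1}^{[#2]}}
\newcommand{\claim}[2]{\medskip\noindent\textbf{Claim #1.} \emph{#2}\smallskip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[An absolute bound for locally quasiprimitive graphs]{An absolute bound on the depth of vertex stabilisers in locally quasiprimitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is a constant $c$, independent of the valency, with the following property. If a vertex-transitive group of automorphisms of a connected graph has finite stabilisers and quasiprimitive local action $L$, then only the identity fixes a ball of radius $c$ pointwise, and a stabiliser has order at most $|L|^c$. This is a strong form of the conjectures of Weiss and Praeger. The proof applies the amalgam method to filtrations in place of subgroups.
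\end{abstract}

\maketitle

\section{Introduction}

Tutte's theorem \cite{Tutte1,Tutte2} implies that an element of an arc-transitive group of automorphisms of a finite connected cubic graph is determined by its action on one ball of radius three. We show that such rigidity holds for every quasiprimitive local action, with a single radius that serves for all valencies. The statement needs some notation. Let $\Gamma$ be a connected graph and $G$ a vertex-transitive group of automorphisms with finite vertex stabilisers. The pair $(\Gamma,G)$ is \emph{locally $L$} if $L$ is the permutation group $G_x^{\Gamma(x)}$ that a stabiliser $G_x$ induces on the neighbourhood $\Gamma(x)$. The pointwise stabiliser of the ball of radius $r$ about $x$ is denoted $\vst{x}{r}$. A transitive group is \emph{quasiprimitive} if all its nontrivial normal subgroups are transitive, as is the case for primitive groups.

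\begin{thm}\label{main}
There is an absolute constant $c$ such that, for every quasiprimitive group $L$, every locally $L$ pair $(\Gamma,G)$ and every vertex $x$,
\begin{itemize}
\item[(a)] $\vst{x}{c}=1$, and
\item[(b)] $|G_x|\le |L|^c$.
\end{itemize}
\end{thm}

Weiss \cite{Wconj} conjectured that $|G_x|$ is bounded by some function of the valency when $L$ is primitive, and Praeger \cite{Praeger} made the same conjecture for quasiprimitive $L$. Both conjectures follow from Theorem~\ref{main}. They are equivalent to the vanishing of $\vst{x}{r}$ for an $r$ that may grow with the valency, and the content of (a) is that it does not grow.

A radius independent of the valency was known for certain families. Trofimov and Weiss \cite{TW1}, relying on a long series of papers by Trofimov, obtained $\vst{x}{6}=1$ when $L$ is $2$-transitive, and they treated linear groups acting on subspaces in \cite{TW1,TW2}. Spiga \cite{SpCGT}, completing work of Weiss \cite{Waff}, proved that $\vst{x}{4}=1$ for primitive groups of affine type, and he settled the twisted wreath type in \cite{SpTW}. Trofimov \cite{Trof} confirmed the Weiss Conjecture outside the almost simple and product action types. With a global hypothesis in place of a local one, Kondrat'ev and Trofimov \cite{KT} strengthened the Sims Conjecture by showing that $\vst{x}{6}=1$ when $G$ is finite and primitive on vertices. Part (a) is the corresponding strengthening of the Weiss Conjecture.

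Some assumption on $L$ is needed. Poto\v{c}nik, Spiga and Verret \cite{PSV} showed that, for a fixed transitive $L$, the order of $G_x$ is unbounded unless $L$ is \emph{semiprimitive}, meaning that its intransitive normal subgroups are semiregular. Our starting point was the paper of Giudici and Morgan \cite{GM}, who obtained $\vst{x}{4}=1$ for all the semiprimitive groups $3^n{:}2$.

The proof in \cite{GM} follows a central subgroup of $Q_x=\mathrm O_p(\vst{x}{1})$ along a path, where $p$ is the prime given by the Thompson--Wielandt Theorem. We instead move a whole filtration of $Q_x$ across an edge and average it. This gives a weighted bound on the lower central factors of any normal subgroup of $Q_x$ (Theorem~\ref{flow}). A particular normal subgroup $B_x$ then turns out to have absolutely bounded nilpotency class, and this bounds the radius. The main difficulty comes from classical groups of large rank in characteristic $p$, whose natural modules are too small to be controlled by counting. It is overcome in Proposition~\ref{small}. The classification of finite simple groups is used.

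Our filtrations are a real-indexed version of Lazard's $N$-series \cite{Lazard}. The averaging is a Harder--Narasimhan construction, and its compatibility with commutators is an analogue of the tensor product theorem for filtered spaces \cite{FW,Totaro}. We prove it by convex projection, in the spirit of Cornut \cite{Cornut}. We also use the measuring argument of Chermak and Delgado \cite{CD}.

\section{Preliminaries}

Throughout, $p$ is a prime, logarithms are to base $2$ and modules are finite-dimensional. We write $a\ll b$, $b\gg a$ or $a=O(b)$ if $a\le Cb$ for an absolute constant $C$. The first lemma follows from \cite[8.2.7 and 8.4.2]{KS}.

\begin{lem}[Coprime action]\label{coprime}
Let the finite group $E$ act on the finite $p$-group $P$.
\begin{itemize}
\item[(a)] If $E=\mathrm O^p(E)$, then $[P,E,E]=[P,E]$.
\item[(b)] If $E$ is a $p'$-group, then $P=[P,E]C_P(E)$, and the product is direct if $P$ is abelian.
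\end{itemize}
\end{lem}

\begin{thm}\label{quoted}
Let $T$ be a finite nonabelian simple group.
\begin{itemize}
\item[(a)] \cite{Palfy,Wolf} A soluble group acting faithfully and completely reducibly on a finite vector space $M$ has order at most $|M|^{9/4}$.
\item[(b)] \cite{LS} If $S$ is a union of conjugacy classes of $T$ and $|S|>1$, then $S^m=T$ for some $m\ll\log|T|/\log|S|$.
\item[(c)] \cite{King,MSW} The group $T$ is generated by an involution $t$ and an element $g$ of prime order. It is also generated by at most four involutions.
\end{itemize}
\end{thm}

In (c) the order of $g$ is odd and $T=\grp{g,g^t}$. So, for any $p$, the group $T$ is generated by at most four $p'$-elements. For orders and Schur multipliers of simple groups we refer to \cite[Chapter 5]{KL}.

For the rest of this section, $T$ is a simple classical group over $\F_q$, where $q=p^f$, and its natural module $V$ has dimension $n\ge50$. The universal cover $K$ of $T$ is $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$ or $\mathrm{Spin}^\epsilon_n(q)$, where in the last case $q$ is odd if $n$ is. Let $X=K^k$.

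By Steinberg's theorems \cite[\S5.4]{KL}, an irreducible $\ba\F_pX$-module is a tensor product of Frobenius twists of restricted irreducible modules. There are $kf$ \emph{positions} in this product, $f$ for each direct factor of $X$. By \cite[Theorem 5.1]{Lubeck}, a nontrivial restricted irreducible module is $V$ or $V^*$, or has dimension at least $n^2/4$. Call an $\F_pX$-module $U$ \emph{small} if every composition factor of $U\otimes\ba\F_p$ has dimension $1$ or $n$. Such a factor is trivial, or is a twist of $V$ or $V^*$ for one direct factor of $X$.

\begin{prop}\label{big}
Let $U$ be an $\F_pX$-module that is not small. Suppose that its isomorphism type is preserved by a group of automorphisms of $X$ that is transitive on the $k$ factors. Then $\log|U|\ge\frac k4\log|T|$.
\end{prop}
\begin{proof}
Consider the composition factors of $U\otimes\ba\F_p$ of dimension other than $1$ and $n$. Their isomorphism types are permuted by the given automorphisms and by the Frobenius twist, so each of the $kf$ positions is nontrivial in at least one of them. One that is nontrivial in exactly $j$ positions has dimension at least $jn^2/4$. Hence $\dim U\ge kfn^2/4$, while $|T|\le q^{n^2}$.
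\end{proof}

The next result says that long products of operators on a small module force non-small modules to appear in the Lie algebra that the operators generate.

\begin{prop}\label{small}
Let $U$ be a small module, and let $\Lie_1,\Lie_2,\dots$ be $X$-submodules of $\mathrm{End}_{\F_p}(U)$ under conjugation. Suppose that $\Lie_1=[\Lie_1,X]$, and that $\xi\eta-\eta\xi\in\Lie_{j+1}$ whenever $\xi\in\Lie_1$ and $\eta\in\Lie_j$. If $\Lie_l$ and $\Lie_{l+1}$ are small, then $\Lie_1^{\,l+2}U=0$.
\end{prop}
\begin{proof}
Fix a standard basis of $V$ containing vectors $v_1,\dots,v_8$ and, unless $K=\mathrm{SL}_n(q)$, their hyperbolic partners $v_1',\dots,v_8'$. For $1\le a\le4$ let the \emph{block} $V^a$ be spanned by $v_{2a-1},v_{2a}$ and their partners. There is a subgroup $\mathrm{SL}_8(p)$ of $K$ acting naturally on the $v_i$, dually on the $v_i'$ and trivially on the other basis vectors. Embed it diagonally in $X$.

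Identify $\F_p^8$ with $\F_{p^2}^4$, one coordinate for each block. Let $d_a\in\mathrm{SL}_8(p)$ multiply coordinate $a$ by a fixed element of order $p+1$. Then $[V,d_a]=V^a$, and the normal closure of $d_a$ is $X$. Let $e_a$ be the projection of $U$ onto $U^a=[U,d_a]$ along $C_U(d_a)$. For $a\ne b$ the idempotent $e_ae_b$ vanishes on every composition factor of $U$, so it is zero. With $e_0=1-e_1-\dots-e_4$ and $U^0=e_0U$ we have $U=U^0\oplus\dots\oplus U^4$. Below, $a$ and $b$ are distinct elements of $\{1,\dots,4\}$, and $r,s\in\{0,\dots,4\}$.

A perfect group that centralises the factors of a series in a module centralises the module. We apply this to two kinds of subgroup.

First, let $C_a$ be generated by the root subgroups of $X$ that do not involve block $a$, and $C_{ab}$ by those that involve neither $a$ nor $b$. These are products of classical groups of large rank, so are perfect. A root subgroup involves at most two blocks, so the groups $C_{ab}$ generate $X$. The group $C_a$ commutes with $d_a$, and inspection of the composition factors of $U$ shows that it centralises $U^a$.

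Second, let $S_{ab}\cong\mathrm{SL}_2(p^2)$ act on coordinates $a$ and $b$. It commutes with $d_ad_b$, so it preserves $U^a\oplus U^b$ and centralises the sum of the other $U^r$. It contains an element $\pi$ with $\pi U^a=U^b$. It also contains a matrix $\theta$ with four nonzero entries. Both $e_a\colon\theta U^a\to U^a$ and $e_b\colon\theta U^a\to U^b$ are bijective, since this holds on each composition factor. Thus $\theta U^a$ is the graph of an isomorphism $U^a\to U^b$. The same is true in every quotient of $U$.

Put $W_j(a)=(1-e_a)\Lie_jU^a$ and $W_j=\sum_aW_j(a)$.

\claim{1}{$W_j=W_j(a)+W_j(b)$, and $W_j$ is an $X$-submodule.}

The space $W_j(a)$ is invariant under the centraliser of $d_a$, so it is the sum of the spaces $e_r\Lie_jU^a$ with $r\ne a$. If $r\notin\{a,b\}$, then $e_r\pi=e_r$, and so $e_r\Lie_jU^a=e_r\Lie_jU^b$. Hence $e_r\Lie_jU^a$ is the same for all $a\ne r$, which gives the first assertion. It follows that $W_j$ is invariant under every $C_{ab}$.

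\claim{2}{$\Lie_1W_j\subseteq W_{j+1}$.}

The $\xi\in\Lie_1$ with $\xi W_j\subseteq W_{j+1}$ form a submodule. Since $[\Lie_1,d_1]$ generates the module $[\Lie_1,X]=\Lie_1$, it suffices to treat $0\ne\xi\in[\Lie_1,d_1]$. By coprime action we may assume that there is a set $I\subseteq\{1,\dots,4\}$, containing $1$, such that $\xi\in[\Lie_1,d_a]$ for $a\in I$ and $\xi$ commutes with $d_a$ for $a\notin I$.

If $a\notin\{r,s\}$, then $d_a$ centralises $e_r\mathrm{End}(U)e_s$. So $e_r\xi e_s\ne0$ implies $I\subseteq\{r,s\}$. In particular $|I|\le2$, and we can choose $a,b\notin I$. Then $\xi e_a=e_a\xi=e_a\xi e_a=0$. For $\eta\in\Lie_j$ and $u\in U^a$ we obtain
\[
\xi(1-e_a)\eta u=(1-e_a)(\xi\eta-\eta\xi)u\in W_{j+1}.
\]
The same holds for $b$, and Claim 1 completes the argument.

\claim{3}{$\Lie_1[U,X]\subseteq W_1$.}

Let $\ba U=U/W_1$. Each $\xi\in\Lie_1$ induces a map $\ba\xi\colon U\to\ba U$ taking $U^a$ into $\ba U^a$ for all $a$. As $\Lie_1$ is $X$-invariant, $\ba\xi$ also takes $\theta U^a$ into $\theta\ba U^a$. These two spaces are graphs of isomorphisms, so $\ba\xi$ vanishes on $U^a$ if and only if it vanishes on $U^b$. Thus $\mathfrak M=\{\xi\in\Lie_1\mid\ba\xi U^a=0\}$ does not depend on $a$. Since $C_a$ centralises $U^a$ and $\ba U^a$, we have $[\Lie_1,C_a]\subseteq\mathfrak M$. The groups $C_a$ generate $X$, so $\mathfrak M=\Lie_1$. Hence $\Lie_1U^1\subseteq W_1$, and the claim follows because $U^1$ generates the module $[U,X]$.

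\claim{4}{If $\Lie_j$ is small, then $X$ centralises $W_j$.}

As for $U$, we have $[\Lie_j,d_a,d_b]=0$. The space $e_a\Lie_je_b$ is a quotient of $\Lie_j$ as a $\grp{d_a,d_b}$-module, and neither $d_a$ nor $d_b$ fixes a nonzero element of it. So it is zero. Hence the submodule $W_j$ lies in $U^0$, and is centralised by $d_1$ and therefore by $X$.

\medskip
Claims 2 and 3 give $\Lie_1^{\,j}[U,X]\subseteq W_j$. The space $\Lie_1$ is spanned by elements
\[
g\xi g^{-1}-\xi=(g-1)\xi g^{-1}+\xi(g^{-1}-1)\qquad(g\in X,\ \xi\in\Lie_1).
\]
So $\Lie_1U'\subseteq[U',X]+\Lie_1[U',X]$ for every $\Lie_1$-invariant submodule $U'$. Taking $U'=U$ shows that $\Lie_1^{\,l+1}U\subseteq W_l+W_{l+1}$, which $X$ centralises by Claim 4. Taking $U'=\Lie_1^{\,l+1}U$ now gives $\Lie_1^{\,l+2}U=0$.
\end{proof}

\section{Filtrations}

Let $P$ be a nontrivial finite $p$-group. A \emph{filtration} of $P$ is a descending family $F=(F_t)_{t\ge0}$ of normal subgroups with $F_0=P$, with $F_t=1$ for large $t$, and with $F_t=\bigcap_{s<t}F_s$ for $t>0$. Write $F_{t+}=\bigcup_{s>t}F_s$; we allow $F_{0+}\ne P$. We call $F$ an \emph{$N$-series} if $[F_s,F_t]\le F_{s+t}$ for all $s$ and $t$. The \emph{height} $h(F)$ is the largest $t$ with $F_t\ne1$. For $A\trianglelefteq P$ and filtrations $F,F'$ put
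\[
\deg_F(A)=\int_0^\infty\log|A\cap F_t|\,dt,\qquad \deg F=\deg_F(P),\qquad \grp{F,F'}=\int_0^\infty\deg_F(F'_t)\,dt.
\]
The pairing is symmetric, and we write $\|F\|^2=\grp{F,F}$. Positive multiples and sums are defined by
\[
(\lambda F)_t=F_{t/\lambda},\qquad (F+F')_t=\prod_{0\le s\le t}(F_s\cap F'_{t-s}).
\]
Replacing $F$ by $\lambda F$ multiplies its height, its degree and its pairings by $\lambda$.

\begin{lem}\label{sum}
Let $F$, $F'$ and $F''$ be filtrations of $P$.
\begin{itemize}
\item[(i)] If $F$ and $F'$ are $N$-series, then so is $F+F'$.
\item[(ii)] $\deg(F+F')=\deg F+\deg F'$ and $\|F+F'\|^2=\|F\|^2+2\grp{F,F'}+\|F'\|^2$.
\item[(iii)] $2\grp{F,F'}\le\|F\|^2+\|F'\|^2$, with equality only if $F=F'$.
\item[(iv)] $\grp{F+F',F''}\ge\grp{F,F''}+\grp{F',F''}$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) holds because commutators distribute over products of normal subgroups. Let $\Lambda$ consist of $0$ and the finitely many points where $F$ or $F'$ jumps. For $a,b\in\Lambda$ put
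\[
n_{ab}=\log|F_a\cap F'_b:(F_{a+}\cap F'_b)(F_a\cap F'_{b+})|.
\]
Two chains in a modular lattice generate a distributive lattice. Adding one pair at a time therefore shows that, for every upward closed subset $\Delta$ of $\Lambda^2$,
\[
\log\Big|\prod_{(a,b)\in\Delta}(F_a\cap F'_b)\Big|=\sum_{(a,b)\in\Delta}n_{ab}.
\]
So $F$, $F'$ and $F+F'$ have degrees $\sum an_{ab}$, $\sum bn_{ab}$ and $\sum(a+b)n_{ab}$. Their squared norms are $\sum a^2n_{ab}$, $\sum b^2n_{ab}$ and $\sum(a+b)^2n_{ab}$, and $\grp{F,F'}=\sum ab\,n_{ab}$. This gives (ii) and the inequality in (iii). Equality forces $n_{ab}=0$ for $a\ne b$, and then $|F_t|=|F_t\cap F'_t|=|F'_t|$ for all $t$.

For $A\trianglelefteq P$, the sum of the restrictions of $F$ and $F'$ to $A$ lies termwise in the restriction of $F+F'$. By (ii), $\deg_{F+F'}(A)\ge\deg_F(A)+\deg_{F'}(A)$, and (iv) follows.
\end{proof}

A filtration is determined by the function $w(g)=\max\{t\mid g\in F_t\}$ on $P\setminus\{1\}$. In this way the filtrations form a closed subset of a Euclidean space, on which the degree and the pairing are continuous. A \emph{cone} is a nonempty closed set of filtrations that is preserved by sums and positive multiples. The $N$-series form a cone, as do the filtrations invariant under a given group of automorphisms.

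\begin{lem}\label{proj}
Let $\mathcal C$ be a cone and $F$ a filtration. There is a unique $\Pi\in\mathcal C$, called the projection of $F$, such that $\grp{F,C}\le\grp{\Pi,C}$ for all $C\in\mathcal C$, with equality for $C=\Pi$.
\end{lem}
\begin{proof}
Let $\phi(C)=2\grp{F,C}-\|C\|^2$. Since $\phi(C)\le2h(C)\deg F-h(C)^2$, the function $\phi$ attains a maximum on $\mathcal C$, say at $\Pi$. By Lemma~\ref{sum},
\[
0\ge\phi(\Pi+\lambda C)-\phi(\Pi)\ge2\lambda\big(\grp{F,C}-\grp{\Pi,C}\big)-\lambda^2\|C\|^2.
\]
Letting $\lambda\to0$ gives the inequality. The equality holds because $\phi(\lambda\Pi)$ is maximal at $\lambda=1$. If $\Pi'$ has the same properties, then $\|\Pi\|^2$ and $\|\Pi'\|^2$ are both at most $\grp{\Pi,\Pi'}$, so $\Pi=\Pi'$ by Lemma~\ref{sum}(iii).
\end{proof}

\begin{prop}\label{average}
Let $P$ be normal in a group $X$, and let $F$ be an $N$-series of $P$. The projection $F^*$ of $F$ to the cone of $X$-invariant filtrations is an $N$-series, and the following hold.
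\begin{itemize}
\item[(i)] $\deg F^*=\deg F$ and $F_{0+}\le F^*_{0+}$.
\item[(ii)] If $t>0$ and $K\le F^*_t$ is normal in $X$, then $\deg_F(F^*_t)-\deg_F(K)\ge t\log|F^*_t:K|$.
\item[(iii)] If $t=h(F^*)$, then $F^*_t\cap F_t\ne1$. In particular $h(F^*)\le h(F)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\Pi$ be the projection of $F^*$ to the cone of $N$-series. By uniqueness it is $X$-invariant. Using first that $F$ is an $N$-series and then that $\Pi$ is invariant, we get
\[
\|F^*\|^2=\grp{F^*,F}\le\grp{\Pi,F}\le\grp{\Pi,F^*}=\|\Pi\|^2.
\]
By Lemma~\ref{sum}(iii), $F^*=\Pi$, so $F^*$ is an $N$-series.

Let $A\le P$ be normal in $X$. Pairing with the filtration that equals $A$ on $(0,1]$ and is trivial afterwards gives $\deg_F(A)\le\deg_{F^*}(A)$. Since $\grp{F,F^*}=\|F^*\|^2$, equality holds when $A=F^*_t$ with $t>0$. Thus
\[
\deg F\le\deg F^*=\deg_{F^*}(F^*_{0+})=\deg_F(F^*_{0+})\le\deg F,
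\]
which proves (i). The left side of (ii) is at least $\deg_{F^*}(F^*_t)-\deg_{F^*}(K)$, and this is at least $t\log|F^*_t:K|$. Part (iii) is clear if $t=0$, and otherwise follows from (ii) with $K=1$.
\end{proof}

\section{Amalgam method}

Let $(\Gamma,G)$ be locally $L$, with $L$ quasiprimitive. Then $G$ is arc-transitive. Fix an edge $\{x,y\}$, and put $G_{xy}=G_x\cap G_y$ and $\vst{xy}{1}=\vst{x}{1}\cap\vst{y}{1}$. Note that $|G_x:\vst{xy}{1}|\le|L|^2$. The first two lemmas are standard in this subject; compare \cite{GM,GM2,SpCGT}.

\begin{lem}\label{fund}
If $K\le G_{xy}$, and $N_{G_v}(K)$ is transitive on $\Gamma(v)$ for both $v=x$ and $v=y$, then $K=1$.
\end{lem}
\begin{proof}
By connectedness $N_G(K)$ is edge-transitive, so $K$ fixes both ends of every edge.
\end{proof}

If $\vst{xy}{1}=1$, then Theorem~\ref{main} holds with $c=2$, so assume otherwise. The Thompson--Wielandt Theorem, in the form \cite[Corollary 3]{SpThW}, states that $\vst{xy}{1}$ is a $p$-group for some prime $p$. For each vertex $v$ define
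\[
Q_v=\mathrm O_p(\vst{v}{1}),\qquad H_v=Q_v\grp{Q_u\mid u\in\Gamma(v)},\qquad E_v=\mathrm O^p(H_v),\qquad B_v=[Q_v,E_v].
\]
Then $\vst{x}{2}\le\vst{xy}{1}=Q_x\cap Q_y=\vst{x}{1}\cap Q_y$. Bars denote images in $G_x/Q_x$, and we put $Z=H_x\cap\vst{x}{1}$.

\begin{lem}\label{basic}
\leavevmode
\begin{itemize}
\item[(i)] A normal subgroup of $G_x$ either lies in $\vst{x}{1}$ or contains $E_x$.
\item[(ii)] $N:=E_x^{\Gamma(x)}$ is the unique minimal normal subgroup of $L$, and is not a $p$-group.
\item[(iii)] $\ba{H_x}=\ba{E_x}\,\ba{Q_y}$, and $\ba Z$ is a central $p'$-subgroup of $\ba{H_x}$.
\item[(iv)] $B_x=[B_x,E_x]\ne1$.
\end{itemize}
\end{lem}
\begin{proof}
If $A\trianglelefteq G_x$ and $A\not\le\vst{x}{1}$, then $A$ is transitive on $\Gamma(x)$. Hence $H_x\le AQ_xQ_y$, and (i) follows.

Lemma~\ref{fund} gives $Q_x\ne Q_y$, so $Q_y$ induces a nontrivial normal $p$-subgroup of the point stabiliser $L_y$. If $L$ had a minimal normal $p$-subgroup, then $L_y$ would act faithfully and irreducibly on it, which is impossible as $\mathrm O_p(L_y)\ne1$. So $\mathrm O_p(L)=1$, and therefore $N\ne1$. By (i), $N$ lies in every minimal normal subgroup of $L$. This proves (ii).

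The first assertion of (iii) holds because $E_x$ is transitive on $\Gamma(x)$. For $u\in\Gamma(x)$ we have $[\vst{x}{1},Q_u]\le\vst{x}{1}\cap Q_u\le Q_x$. So $\ba Z$ is central in $\ba{H_x}$, and it is a $p'$-group by the definition of $Q_x$. Finally, if $B_x=1$, then $E_x$ and $E_y$ centralise $\vst{xy}{1}$, contrary to Lemma~\ref{fund}. Coprime action completes (iv).
\end{proof}

Write $N=T^k$ with $T$ simple, possibly of prime order. If $T$ is nonabelian, then $L\le\mathrm{Aut}(T)\wr\mathrm{Sym}(k)$, and $E_x$ is perfect by Lemma~\ref{basic}(i). In that case $\ba{E_x}$ and $E_x/B_x$ are perfect central extensions of $N$, since the second centre of a perfect group equals its centre. Set
\[
\tau=\begin{cases}kn&\text{if } T\cong\mathrm{Alt}(n)\text{ with }n\ge5,\\ k\log|T|&\text{otherwise.}\end{cases}
\]
Thus $\tau\le\log|L|$. We say that $T$ is \emph{large classical} if it is a classical group in characteristic $p$ of dimension at least $50$, as in Section 2.

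\begin{lem}\label{orderH}
$|\ba{H_x}|\le|N|^6$.
\end{lem}
\begin{proof}
The group $\ba{Q_y}$ embeds in $L$. Suppose that $T$ is nonabelian. Its Schur multiplier has order at most $|T|$, so $|\ba{E_x}|\le|N|^2$. A $p$-subgroup of $\mathrm{Sym}(k)$ has order at most $2^k$, and $|\mathrm{Aut}(T)|\le|T|^2$, so $|\ba{Q_y}|\le|N|^3$.

Suppose that $T$ is abelian. By Clifford's Theorem and Theorem~\ref{quoted}(a), a soluble normal subgroup of a point stabiliser of $L$ has order at most $|N|^{9/4}$. This applies to $Q_y^{\Gamma(x)}$ and to $Z^{\Gamma(y)}$. The latter has $\ba Z$ as a quotient, and $|\ba{H_x}|\le|N||\ba Z||\ba{Q_y}|$.
\end{proof}

\begin{prop}\label{codim}
There is a number $\nu$ with $0<\nu\ll\tau$ such that, for every nonzero $\F_p\ba{G_x}$-module $M$ with $C_M(E_x)=0$ and every $A\le\ba{Q_y}$,
\[
\rho(A):=1-\frac{\dim C_M(A)}{\dim M}\ge\frac{\log|A|}{\nu}.
\]
\end{prop}
\begin{proof}
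We may assume that $M$ is indecomposable. By Lemma~\ref{basic}(i), $C_{G_x}(M)\le\vst{x}{1}$, so $\ba{Q_y}$ is faithful on $M$. For subgroups $A$ and $A'$ of $\mathrm{GL}(M)$ we have
\[
\rho(\grp{A,A'})+\rho(A\cap A')\le\rho(A)+\rho(A'),
\]
and $\log|\cdot|$ satisfies the reverse inequality. For $1\ne J\le\mathrm{GL}(M)$, let $\mu(J)$ be the maximum of $\log|A|/\rho(A)$ over the nontrivial subgroups $A$ of $J$. The two inequalities show that the join of two subgroups attaining this maximum attains it too. So there is a unique largest one, $A_J$.

First let $J$ be the image of $H_x$. Then $G_x$ normalises $A_J$. By Lemma~\ref{basic}, either $A_J$ contains the image of $E_x$, or it is a $p'$-group. In both cases $C_M(A_J)=0$, in the second because $M$ is indecomposable. Hence $\mu(J)=\log|A_J|\le6\log|N|$. This suffices unless $T=\mathrm{Alt}(n)$ with $n\ge100$, which we now assume.

The group $L$ acts faithfully on $kn$ points, in $k$ blocks of size $n$, and $G_{xy}$ is transitive on the blocks because $L=NL_y$. Take $J=\ba{Q_y}$ and $A=A_J$. Since $G_{xy}$ normalises $A$, the group $A$ moves the same number $s$ of points in each block, and it fixes all blocks or none. As $A$ is a $p$-group, $\log|A|\le ks$. It remains to prove that $\rho(A)\gg s/n$, and this follows from the next two claims.

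\claim{1}{Some $O(n/s)$ conjugates of $A$ generate a group $R$ such that $R_0=R\cap\ba{E_x}$ projects onto each simple factor of $N$.}

Suppose that $A$ fixes no block, and let $\Delta$ contain one block from each $A$-orbit. Choose $g,g'\in\ba{E_x}$ whose coordinates in $N$ are trivial on $\Delta$ and form a generating pair of $T$ on every other block. Given a block $i$, some $a\in A$ maps a block $j$ to $i$, with exactly one of $i$ and $j$ in $\Delta$. The $i$-th coordinates of $[g,a]$ and $[g',a]$ then generate $T$. So we may take $R=\grp{A,A^g,A^{g'}}$.

Suppose that $A$ fixes every block. A point moved by $A$ is moved by at least half of its elements. So on any given block, $A$ induces a permutation $a$ that moves $s'\ge s/2$ points. The centraliser of $a$ in $\mathrm{Sym}(n)$ has order at most $(n-s')!\,n^{s'/2}$. Hence $|a^T|\ge\frac12(\sqrt n/3)^{s'}$, and $\log|a^T|\gg s\log n$. By Theorem~\ref{quoted}(b), applied to $(a^{-1})^Ta^T$, each of two generators of $T$ is a product of $O(n/s)$ $T$-conjugates of $a^{\pm1}$. The conjugating elements for different blocks can be chosen independently in $N$. So $O(n/s)$ conjugates of $A$ generate a group $R$ inducing at least $T$ on each block. The same is then true of $\mathrm O^p(R)\le R_0$.

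\claim{2}{$\rho(R_0)\ge1/2$.}

Write $\ba{E_x}$ as a central product of quasisimple groups $K_1,\dots,K_k$. Let $M_i=C_M(K_1\cdots K_i)$, so that $M_0=M$ and $M_k=0$. Being perfect, $K_i$ has no nonzero fixed point on $M_{i-1}/M_i$. For a noncentral $g\in K_i$ we have $\grp{R_0,R_0^g}\ge[R_0,g]=K_i$. So the fixed spaces of $R_0$ and $R_0^g$ on $M_{i-1}/M_i$ meet trivially, and each has at most half the dimension. Summing over $i$ gives the claim.
\end{proof}

\begin{prop}\label{lower}
Suppose that $T$ is not large classical. If $M$ is an $\F_p\ba{G_x}$-module not centralised by $E_x$, then $\log|M|\gg\tau$.
\end{prop}
\begin{proof}
There is a soluble $p'$-subgroup $D$ of $T$ with $k\log|D|\gg\tau$. Take $D=T$ if $T$ is abelian, and a Sylow $2$- or $3$-subgroup if $T$ is alternating. If $T$ has Lie type in characteristic $r\ne p$, take a Sylow $r$-subgroup, which has order at least $|T|^{1/3}$. If $T$ has Lie type over $\F_q$ in characteristic $p$, then its rank is bounded, and for large $q$ we take a Cartan subgroup, of order $\gg q$. Only finitely many $T$ remain, and for these any subgroup of prime order other than $p$ will do.

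The preimage of $D^k$ in $\ba{E_x}$ is a soluble $p'$-group. It acts completely reducibly on $M$, with kernel inside $\ba Z$ by Lemma~\ref{basic}(i). Theorem~\ref{quoted}(a) gives $|D|^k\le|M|^{9/4}$.
\end{proof}

\begin{thm}\label{flow}
Every $N$-series $F$ of $Q_x$ satisfies $\deg F\le4\nu\,h(F)$.
\end{thm}
\begin{proof}
Let $F$ be a $G_x$-invariant $N$-series of $Q_x$. Conjugation by any element of $G$ taking $x$ to $y$ gives the same $N$-series $F^y$ of $Q_y$. Since $Q_x\le G_y$, the groups $F^y_t\cap Q_x$ with $t>0$ define an $N$-series $F^\circ$ of $Q_x$. Let $F^\dagger=(F^\circ)^*$ be the $G_x$-invariant $N$-series given by Proposition~\ref{average}. Then $h(F^\dagger)\le h(F)$, and the loss of degree is
\[
\varepsilon(F):=\deg F-\deg F^\dagger=\int_0^\infty\log\big|\ba{F^y_t}\big|\,dt.
\]
Let $m(F)$ be the largest $t\ge0$ with $[F_t,E_x]\ne1$. It exists because $B_x\ne1$. We show that a loss of degree forces a loss of height.

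\claim{1}{$m(F^\dagger)\le h(F)-\varepsilon(F)/\nu$.}

Put $t=m(F^\dagger)$ and $h=h(F)$. The claim is clear if $\varepsilon(F)=0$. Proposition~\ref{codim}, applied to any $G_x$-chief factor in $Q_x$ not centralised by $E_x$, gives $\log|\ba{Q_y}|\le\nu$. So $\varepsilon(F)\le\nu h$, which settles the case $t=0$. Assume that $t$ and $\varepsilon(F)$ are positive.

Then $F^y_{0+}\not\le\vst{x}{1}$, while $[Q_x,F^y_{0+}]\le F^\circ_{0+}\le F^\dagger_{0+}$. Applying Lemma~\ref{basic}(i) to the centraliser of $Q_x/F^\dagger_{0+}$ gives $B_x\le F^\dagger_{0+}$. The group $A=F^\dagger_t/F^\dagger_{t+}$ is centralised by $F^\dagger_{0+}$. So it is abelian, and the actions of $Q_x$ and $E_x$ on it commute. By the choice of $t$ and coprime action, $[A,E_x]\ne1$. For a $Q_x$-invariant subgroup $D$ of $A$, write $\Psi(D)=[D,Q_x]D^p$. Then
\[
[\Psi(A),E_x]=\Psi([A,E_x])<[A,E_x]=[A,E_x,E_x],
\]
so $E_x$ does not centralise $A/\Psi(A)$. Factoring out the fixed points of $E_x$ on $A/\Psi(A)$, we obtain a nonzero $\F_p\ba{G_x}$-module $M=F^\dagger_t/K$. By coprime action, $C_M(E_x)=0$.

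For $0<s<h$ let $M_s$ be the image of $F^\dagger_t\cap F^y_s$ in $M$. Since $F^y$ is an $N$-series of height $h$, the group $F^y_{(h-s)+}$ centralises $M_s$. Propositions~\ref{average}(ii) and~\ref{codim} give
\[
t\le\int_0^h\frac{\log|M_s|}{\log|M|}\,ds\le\int_0^h\Big(1-\frac1\nu\log\big|\ba{F^y_{(h-s)+}}\big|\Big)\,ds=h-\frac{\varepsilon(F)}\nu.
\]

\claim{2}{$h(F^\dagger)\le\max\{m(F),m(F^\dagger)\}$.}

Suppose that $t=h(F^\dagger)$ exceeds both numbers. Then $F^\dagger_t\cap F^y_t$ is centralised by $E_x$ and by $E_y$. It is nontrivial by Proposition~\ref{average}(iii), contrary to Lemma~\ref{fund}.

\medskip
Let $\sigma$ be the largest degree of an $N$-series of $Q_x$ of height at most $1$. It exists by compactness, and it is positive because $Z(Q_x)\ne1$. By scaling, it suffices to prove that $\sigma\le4\nu$. By Proposition~\ref{average}, the maximum is attained by a $G_x$-invariant series $F^{(0)}$. Define $G_x$-invariant $N$-series by
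\[
F^{(i+1)}=\tfrac12\big(F^{(i)}+F^{(i)\dagger}\big),
\]
and put $h_i=h(F^{(i)})$ and $\varepsilon_i=\varepsilon(F^{(i)})$. Then
\begin{equation}\label{step}
\deg F^{(i+1)}=\deg F^{(i)}-\tfrac12\varepsilon_i,\qquad h_{i+1}\le\tfrac12\big(h_i+h(F^{(i)\dagger})\big)\le h_i.
\end{equation}
Also $F^{(i+1)}_t$ contains $F^{(i)}_{2t}$ and $F^{(i)\dagger}_{2t}$. In particular $\varepsilon_{i+1}\ge\varepsilon_i/2$.

\claim{3}{$h_{i+2}\le h_i-\varepsilon_i/(4\nu)$.}

If $2t>h_i+m(F^{(i)\dagger})$, then $E_x$ centralises every factor $F^{(i)}_s\cap F^{(i)\dagger}_{2t-s}$ of $F^{(i+1)}_t$. So Claim 1 gives $m(F^{(i+1)})\le h_i-\varepsilon_i/(2\nu)$. It also gives
\[
m(F^{(i+1)\dagger})\le h_{i+1}-\varepsilon_{i+1}/\nu\le h_i-\varepsilon_i/(2\nu).
\]
By Claim 2, $h(F^{(i+1)\dagger})\le h_i-\varepsilon_i/(2\nu)$, and \eqref{step} yields the claim.

\claim{4}{Some $\varepsilon_i$ is positive.}

The groups $F^{(i)}_{0+}$ are nontrivial and ascending, so $F^{(i+1)}_{0+}=F^{(i)}_{0+}$ for some $i$. If $\varepsilon_i=0$, then $(F^{(i)})^y_{0+}\le Q_x$, and Proposition~\ref{average}(i) gives $(F^{(i)})^y_{0+}\le F^{(i)\dagger}_{0+}\le F^{(i)}_{0+}$. The outer terms have the same order. So $F^{(i)}_{0+}$ is normal in both $G_x$ and $G_y$, contrary to Lemma~\ref{fund}.

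\medskip
Let $h_\infty=\lim h_i$. Claims 3 and 4 give $0<\sum_i\varepsilon_i\le8\nu(1-h_\infty)$, so $h_\infty<1$. On the other hand $\deg F^{(i)}\le\sigma h_i$ for all $i$, so \eqref{step} gives $\sigma-\frac12\sum_i\varepsilon_i\le\sigma h_\infty$. Therefore $\sigma(1-h_\infty)\le4\nu(1-h_\infty)$, and $\sigma\le4\nu$.
\end{proof}

\begin{thm}\label{class}
The nilpotency class of $B_x$ is bounded by an absolute constant, and $\log|B_x|\ll\tau$.
\end{thm}
\begin{proof}
Let $\ell$ be the class and let $\gamma_i=\gamma_i(B_x)$. The groups $\gamma_{\lceil\ell t\rceil}$ with $t>0$ define an $N$-series of $Q_x$ of height $1$. By Theorem~\ref{flow},
\begin{equation}\label{weighted}
\sum_{i=1}^\ell i\log|\gamma_i:\gamma_{i+1}|\le4\nu\ell\ll\tau\ell.
\end{equation}
It therefore suffices to bound $\ell$.

Let $\Lie_i=(\gamma_i/\gamma_{i+1})\otimes\F_p$. The graded Lie algebra $\bigoplus_i\Lie_i$ is generated by $\Lie_1$, and $\Lie_i\ne0$ for $i\le\ell$. The group $G_x$ acts on it with $B_x$ acting trivially, and $\Lie_1=[\Lie_1,E_x]$. If $T$ is large classical, then $E_x/B_x$ is a quotient of the group $X$ of Section 2, and we call $i$ \emph{heavy} if $\Lie_i$ is not small. Otherwise we call $i$ \emph{heavy} if $E_x$ does not centralise $\Lie_i$, and hence does not centralise some $G_x$-composition factor of $\Lie_i$. By Propositions~\ref{big} and~\ref{lower}, $\log|\Lie_i|\gg\tau$ for every heavy $i$. So by \eqref{weighted} there is an absolute constant $\kappa$ such that the heavy indices have sum at most $\kappa\ell$.

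At most $2\kappa$ heavy indices lie in $[\ell/2,\ell]$. We may assume that $\ell$ is large. Then this interval contains consecutive integers $i,\dots,i+j$, none of them heavy, with $j\ge3$ and
\begin{equation}\label{run}
j+1\ge\frac{\ell/2-2\kappa}{2\kappa+1}.
\end{equation}
If $T$ is not large classical, then $E_x$ centralises $\Lie_i$ and $\Lie_{i+1}$. As $\Lie_1=[\Lie_1,E_x]$, the bracket $\Lie_1\times\Lie_i\to\Lie_{i+1}$ vanishes, a contradiction.

So $T$ is large classical, and $U=\Lie_i\oplus\dots\oplus\Lie_{i+j}$ is small. Regarded as a quotient of two ideals, $U$ is a module for the Lie algebra, and $\Lie_1^{\,j}U=\Lie_{i+j}\ne0$. Apply Proposition~\ref{small} to the images of $\Lie_1,\Lie_2,\dots$ in $\mathrm{End}(U)$. It shows that one of $l$ and $l+1$ is heavy whenever $1\le l\le j-2$. Summing over odd $l$ gives $(j-2)^2/4\le\kappa\ell$. Together with \eqref{run}, this bounds $\ell$ in terms of $\kappa$.
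\end{proof}

The two parts of Theorem~\ref{main} are obtained by combining Theorem~\ref{class} with the next two lemmas.

\begin{lem}\label{radius}
If $B_x$ has class $\ell$, then $\vst{x}{3\cdot4^\ell}=1$.
\end{lem}
\begin{proof}
Both $B_x$ and $B_y$ are normal in $G_{xy}$. By Fitting's Theorem, $Y_x=B_xB_y\cap Q_x$ has class at most $2\ell$. Since $B_x\le Y_x\le Q_x$, the group $Y_x$ is normalised by $E_xG_{xy}=G_x$. So it does not depend on the neighbour $y$, and we obtain a group $Y_v$ for each vertex $v$. For adjacent $u$ and $v$ we have $Y_v\cap Q_u\le Y_u$.

We claim that if $t\ge1$ and $\vst{x}{t+2}\ne1$, then for every $A\le G_x$,
\begin{equation}\label{depth}
A\not\le\vst{x}{t}\quad\Longrightarrow\quad[A,Y_x]\not\le\vst{x}{2t+2}.
\end{equation}
Choose a vertex $v$ at distance at most $t-1$ from $x$ with $A\le G_v$ and $A\not\le\vst{v}{1}$. Let $D=[\vst{v}{t+1},E_v]\le Y_v$. For each $u$ on a shortest path from $v$ to $x$ we have $D\le\vst{u}{2}\le Q_u$. Hence $D\le Y_x$.

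If \eqref{depth} fails, then $[A,D]\le\vst{x}{2t+2}\le\vst{v}{t+3}$. By Lemma~\ref{basic}(i), $E_v$ centralises $D$ modulo $\vst{v}{t+3}$, and coprime action gives $D=[D,E_v]\le\vst{v}{t+3}$. For $u\in\Gamma(v)$ the group $\vst{u}{t+2}$ lies between $\vst{v}{t+3}$ and $\vst{v}{t+1}$, so it is normalised by $E_v$ as well as by $G_u$. It is trivial by Lemma~\ref{fund}, and this contradiction proves \eqref{depth}.

Suppose that $\vst{x}{3\cdot4^\ell}\ne1$. Let $t_i=3\cdot2^i-2$, so that $t_0=1$ and $t_{i+1}=2t_i+2$. Starting from $A=E_x$, repeated use of \eqref{depth} gives $\gamma_i(Y_x)\not\le\vst{x}{t_i}$ for $1\le i\le2\ell+1$. But $\gamma_{2\ell+1}(Y_x)=1$.
\end{proof}

\begin{lem}\label{order}
$|G_x|\le|L|^2|B_x|^8$.
\end{lem}
\begin{proof}
Let $D_1,\dots,D_4$ be $p'$-subgroups that generate $T$. By Lemma~\ref{basic}(iii) and the Schur--Zassenhaus Theorem, $E_x$ has $p'$-subgroups $P_j$ inducing $D_j^k$ on $\Gamma(x)$. They generate a subgroup that is transitive on $\Gamma(x)$. Coprime action gives $Q_x=B_xC_{Q_x}(P_j)$, so the centraliser $R_x$ of this subgroup in $Q_x$ has index at most $|B_x|^4$. Define $R_y\le Q_y$ in the same way. Lemma~\ref{fund} gives $R_x\cap R_y=1$, and hence $|\vst{xy}{1}|=|Q_x\cap Q_y|\le|B_x|^8$.
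\end{proof}

\begin{rem}
We have not computed $c$, and the value given by this proof is very large. It would be interesting to know whether radius $6$, which suffices for $2$-transitive groups, suffices for all quasiprimitive groups. We also do not know whether Theorem~\ref{main} extends to all semiprimitive groups. There, different chief factors of $Q_x$ may involve unrelated quotients of $L$, so the estimates of Propositions~\ref{codim} and~\ref{lower} need not match.
\end{rem}

\end{document}
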